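\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hess}{Hess}

\title[Global rigidity under an entropy assumption]{Global scattering and marked boundary rigidity under an entropy assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth compact $n$-manifold with strictly convex boundary and curvature at most $-1$ is determined by its scattering map, provided the entropy of its trapped set is at most $2(n-5)/5$, or at most $(1-o(1))n$ as $n\to\infty$. The competing manifold is only assumed to have strictly convex boundary. In particular, these manifolds are \textit{globally} lens rigid and marked boundary rigid.
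\end{abstract}

\maketitle

All manifolds and metrics below are smooth. The manifolds $M$ and $M'$ are compact and connected, with nonempty boundary.

\section{Introduction}

Let $(M,g)$ be a Riemannian manifold of dimension $n$ with strictly convex boundary. Its \textit{scattering map} sends the vector with which a geodesic enters $M$ to the vector with which it leaves. The \textit{lens data} also record the length of the geodesic. The \textit{marked boundary distance} $d_g(x,y,[\gamma])$ is the least length of a curve joining $x,y\in\partial M$ in the homotopy class $[\gamma]$.

In negative curvature, and more generally when there are no conjugate points and the trapped set is hyperbolic, it is conjectured that the lens data and the marked boundary distance each determine $g$ up to an isometry fixing the boundary \cite[\S1.3]{CGL}. This extends Michel's conjecture \cite{Michel} to manifolds with topology.

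For surfaces, marked boundary rigidity is due to Pestov--Uhlmann \cite{PU} in the simple case, to Guillarmou--Mazzucchelli \cite{GM} in negative curvature and to Erchenko--Lefeuvre \cite{EL} in general. In higher dimension and negative curvature, Guillarmou \cite{Gui} proved deformation rigidity, Lefeuvre \cite{Lef} proved local marked boundary rigidity, and Ceki\'c--Guillarmou--Lefeuvre \cite{CGL} proved local lens rigidity. These results compare metrics which are close to each other. For two real-analytic metrics, the global problem was solved by Guedes Bonthonneau--Guillarmou--J\'ez\'equel \cite{BGJ}.

For smooth metrics, the main global result is that of Stefanov--Uhlmann--Vasy \cite{SUV}, which requires a foliation by strictly convex hypersurfaces. In negative curvature it recovers the metric outside the convex core \cite[\S1.3]{CGL}. It cannot go further, since a closed geodesic cannot lie in a region with such a foliation.

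Our main theorem recovers the metric inside the convex core. We denote by $h$ the critical exponent of $\pi_1(M)$, which is also the topological entropy of the geodesic flow on the trapped set (see \S\ref{ss:prelim}).

\begin{theorem}\label{th0}
Let $(M,g)$ be an $n$-dimensional manifold with strictly convex boundary and sectional curvature at most $-1$. Assume that one of the following holds:
\begin{enumerate}
\item[(i)] $n\geq5$ and $h\leq\frac25(n-5)$;
\item[(ii)] $h\leq(1-\epsilon)n$ for some $\epsilon>0$, and $n\geq n_0(\epsilon)$, where $n_0$ depends only on $\epsilon$.
\end{enumerate}
If $(M',g')$ has strictly convex boundary and the same scattering data as $(M,g)$, then the identification of the boundaries extends to an isometry $(M,g)\to(M',g')$.
\end{theorem}

Nothing is assumed on the topology, curvature, conjugate points or trapped set of $M'$, and $g$ need not be pinched. When $g$ has constant curvature $-1$, $h$ is the Hausdorff dimension of the limit set and is less than $n-1$. So (ii) covers asymptotically the whole range of entropies of hyperbolic manifolds.

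For an example, take a Zariski dense Schottky group acting on $\mathbb H^n$, $n\geq6$, with a limit set of small dimension $h_0$. Its convex core has nonempty interior. Let $M$ be a strictly convex neighborhood of the core. Then (i) applies to every metric on $M$ with strictly convex boundary and curvature at most $-1$ which is $L$-bi-Lipschitz to the hyperbolic one, as long as $Lh_0\leq\frac25(n-5)$.

The proof is a layer stripping argument along hypersurfaces which are not convex. To cross such a hypersurface, it suffices that every covector be conormal to \textit{one} tangent geodesic which bends towards the known region and stays there until it leaves $M$. The main point is to find hypersurfaces with this property. We use the level sets of a Poincar\'e series, and we obtain the escaping geodesics by choosing a direction at random.

Several ingredients come from earlier work. Exponentially weighted normal operators at a convex hypersurface were introduced by Uhlmann--Vasy \cite{UV} and developed in \cite{SUV}; the parabolic scaling we use is that of Vasy \cite{Vasy}. The idea of using just enough geodesics for their conormals to cover the cotangent bundle is due to Stefanov--Uhlmann \cite{SU09}. We pass from the linear to the nonlinear problem by a quadratic estimate and interpolation, as in \cite{CDS,SU04,Lef}. The partial convexity of Patterson--Sullivan potentials in terms of the critical exponent, which has its origin in \cite{BCG}, was used by Connell--McReynolds--Wang \cite{CMW} to bound the cohomological dimension. Here we need to control such a potential along entire geodesics, and not only its Hessian.

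\subsection{Preliminaries}\label{ss:prelim}

Let $\partial_-SM$ and $\partial_+SM$ be the sets of inward and outward unit vectors along $\partial M$. Orthogonal projection identifies both with the open unit ball bundle of $\partial M$. We write $\gamma_v$ for the maximal geodesic with initial velocity $v$. For $v\in\partial_-SM$, let $\ell(v)\in(0,\infty]$ be its length and, if $\ell(v)<\infty$, let $S(v)\in\partial_+SM$ be its final velocity. By strict convexity, geodesics leave $M$ transversally. Hence $\{\ell<\infty\}$ is open, and $\ell$ and $S$ are smooth on it.

We say that $(M,g)$ and $(M',g')$ have the \textit{same scattering data} if there is an isometry $\partial M\to\partial M'$ whose differential identifies $\{\ell<\infty\}$ with $\{\ell'<\infty\}$ and $S$ with $S'$. The first variation formula reads $d\ell=S^*\lambda_\partial-\lambda_\partial$, where $\lambda_\partial$ is the Liouville form of $\partial M$. Therefore, in this situation,
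\begin{equation}\label{eq:length}
\ell'-\ell\ \text{ is locally constant on }\{\ell<\infty\}.
\end{equation}
We call $(M,g)$ \textit{scattering rigid} if it satisfies the conclusion of Theorem \ref{th0}.

We use the following result to start the layer stripping.

\begin{proposition}[{\cite[Theorem 1.1(i)]{SUV}}]\label{prop:suv}
Let $n\geq3$, and let the boundary be strictly convex at a point $p$ for two metrics. If their boundary distance functions agree near $(p,p)$, then the metrics are isometric near $p$ by a diffeomorphism fixing the boundary pointwise.
\end{proposition}

Suppose that $M$ and $M'$ have strictly convex boundaries and the same scattering data. Both $\ell$ and $\ell'$ tend to $0$ at vectors tangent to the boundary, so by \eqref{eq:length} they agree near such vectors. Thus the boundary distances agree near the diagonal. An isometry fixing the boundary preserves the normal geodesics. So Proposition \ref{prop:suv} shows that, for $n\geq3$, the identification $\iota_0$ of boundary normal coordinates is an isometry between collars of $\partial M$ and $\partial M'$.

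If $g$ has no conjugate points, two points of the universal cover $\wt M$ are joined by a unique geodesic, which is minimizing (see \cite[Lemma 2.2]{GM}). Fix an interior point $o\in\wt M$ and let $\mathcal O$ be its orbit under $\pi_1(M)$. The \textit{critical exponent} is
\[
h:=\inf\Big\{s>0:\ \sum_{p\in\mathcal O}e^{-s\,d(o,p)}<\infty\Big\}.
\]
For its interpretation as an entropy and as a dimension, which we shall not use, see \cite{Sul,OP}.

\subsection{Main results}

Theorem \ref{th0} follows from a criterion which involves no curvature assumption.

\begin{definition}\label{def:escape}
A function $F\in\mathcal C^2(M)$ has the \textit{escape property} at an interior point $x$ if every $(n-2)$-dimensional subspace of $\ker dF(x)$ contains a unit vector $v$ such that $\gamma_v$ has finite length,
\[
\Hess F(v,v)>0,\qquad\text{and}\qquad F(\gamma_v(t))>F(x)\ \text{ for all }t\neq0.
\]
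\end{definition}

\begin{theorem}\label{th1}
Let $(M,g)$ have dimension $n\geq3$ and strictly convex boundary. If some function on $M$ has the escape property at every interior point, then $(M,g)$ is scattering rigid.
\end{theorem}

\begin{theorem}\label{th2}
Under the assumptions of Theorem \ref{th0}, there is $s>h$ such that the function on $M$ induced by
\[
F(x)=-\sum_{p\in\mathcal O}\big(\cosh d(x,p)\big)^{-s}
\]
has the escape property at every interior point.
\end{theorem}

Scattering rigidity implies lens rigidity. It also gives a global version of the main theorem of \cite{Lef} for our class of manifolds.

\begin{corollary}\label{coro}
Let $(M,g)$ satisfy the assumptions of Theorem \ref{th0}. Let $g'$ be any metric on $M$ with strictly convex boundary, no conjugate points and the same marked boundary distance as $g$. Then $\phi^*g'=g$ for a diffeomorphism $\phi$ which is the identity on $\partial M$ and is homotopic to the identity.
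\end{corollary}

\subsection{Further developments}

We do not prove the conjectures of \cite{CGL} in full. Theorem \ref{th0} says nothing in dimensions $3$ and $4$, or when the entropy is large. Some restriction on the entropy is inherent in the method. Indeed, suppose that $M$ contains a closed totally geodesic submanifold $Y$ of dimension $n-2$. Then every function $F$ fails to have the escape property at the critical points of $F|_Y$. There are hyperbolic examples of this kind with $h=n-3$. It is natural to ask whether $h<n-3$ always suffices for an escape function to exist.

\section{Technical tools}

In \S\S\ref{ss:normal}--\ref{ss:local} we work in $\R^n$, $n\geq3$, with coordinates $x=(y,r)\in\R^{n-1}\times\R$. The indices $a,b$ run from $1$ to $n-1$. Vectors are written $W=(\bar W,W_n)$, and we set $\Delta_\eps(y,r)=(\eps y,\eps^2r)$. A symmetric $2$-tensor is \textit{tangential} if its components $f_{an}$ and $f_{nn}$ vanish.

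We fix a quadratic form $\alpha$ on $\R^{n-1}$ and a compact set $\Omega=-\Omega\subset\Ss^{n-2}$ such that
\begin{equation}\label{eq:omega}
\alpha>0\text{ on }\Omega,\quad\text{and the interior of $\Omega$ meets every linear hyperplane of }\R^{n-1}.
\end{equation}
By compactness, there is an even smooth function $\chi\geq0$ supported in $\Omega$ such that $\{\chi>0\}$ meets every linear hyperplane. We often write $\alpha$ for $\alpha(\omega)$.

\subsection{The normal operator}\label{ss:normal}

Let $\Gamma^0$ be the torsion-free connection whose geodesics are
\[
t\mapsto(y+t\omega,\ r+\lambda t-\alpha(\omega)t^2).
\]
Its Christoffel symbols are constant, and only those of the form $\Gamma^n_{ab}$ can be nonzero. We call a torsion-free connection $\Gamma$ \textit{admissible} if $\Gamma^k_{nn}=\Gamma^n_{an}=0$, and $\Gamma-\Gamma^0$ is compactly supported with $\mathcal C^m$ norm at most $\eta$. Here $m$ is a large integer depending only on $n$, and $\eta>0$ will be chosen small.

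Fix $T>0$ such that $1+s-\frac34\alpha(\omega)s^2<0$ for all $s\geq T$ and $\omega\in\Omega$. Let $\gamma$ be the $\Gamma$-geodesic starting from $x$ with velocity $v=(\omega,\mu)\in\Omega\times[-1,1]$. If $\eta$ is small, then for $|s|\leq2T$,
\begin{equation}\label{eq:geod}
|y(\gamma(s))-y|\geq\frac{|s|}2,\qquad
r(\gamma(s))\leq r+\mu s-\frac34\alpha s^2\leq r+\frac{\mu^2}{3\alpha}.
\end{equation}
The exponential map of $\Gamma^0$ is a global diffeomorphism. So on any prescribed ball, for $\eta$ small, $\exp_x$ and its inverse are defined and are close to those of $\Gamma^0$, with the derivatives we need, uniformly in $x$.

Choose even cutoff functions $\vartheta$ and $\psi$ with values in $[0,1]$. We take $\vartheta$ equal to $1$ on $[-T,T]$ and supported in $(-2T,2T)$, and $\psi$ equal to $1$ near $0$ and supported in $(-1,1)$. The truncated X-ray transform of a symmetric $2$-tensor $f$ is
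\[
If(x,v):=\int\vartheta(s)\,f_{\gamma(s)}(\dot\gamma(s),\dot\gamma(s))\,ds .
\]

For $0<\eps\leq1$ we use the variable $z=\Delta_\eps^{-1}x$ and the connection $\Gamma_\eps=\Delta_\eps^*\Gamma$. Let $D$ be the symmetrized covariant derivative of $\Gamma_\eps$ on $1$-forms, and set $D_\eps=e^{-z_n}De^{z_n}$. Write $V=(\omega,\lambda)$, and let $z(t)$ be the $\Gamma_\eps$-geodesic starting from $z$ with velocity $V$. The \textit{normal operator} is
\[
\Pi_\eps G(z):=\int_{\Ss^{n-2}}\int_\R\chi(\omega)\psi(\eps\lambda)e^{-\lambda^2/2\alpha}\,V\otimes V
\int_\R\vartheta(\eps t)e^{z_n(t)-z_n}G_{z(t)}(\dot z,\dot z)\,dt\,d\lambda\,d\omega .
\]
Taking $\Gamma=\Gamma^0$ and replacing $\psi,\vartheta$ by $1$ gives Fourier multipliers $D_0$ and $\Pi_0$. Sobolev norms and adjoints refer to the Euclidean structure in $z$.

\begin{lemma}\label{lem:op}
The norms of the operators
\[
D_\eps-D_0:H^3\to H^2,\qquad\Pi_\eps-\Pi_0:H^2\to H^3,\qquad\Pi_\eps D_\eps:L^2\to H^3
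\]
tend to $0$ as $(\eta,\eps)\to0$, uniformly over admissible connections.
\end{lemma}

\begin{proof}
The dilation fixes $\Gamma^0$ and multiplies each Christoffel symbol by a nonnegative power of $\eps$. This gives the first statement.

The integrand defining $\Pi_\eps$ is invariant under $(t,V)\mapsto(-t,-V)$. We may thus restrict to $t>0$ and integrate in the variable $W=tV$, with $dW=t^{n-1}dt\,d\lambda\,d\omega$. Put $w=z(t)-z$. On the support of the integrand, $\Delta_\eps W=\eps t(\omega,\eps\lambda)$ stays in a fixed ball, so $W\mapsto w$ is a diffeomorphism there. By Taylor's formula, $\exp_x^{-1}(x+u)=u+Q(x,u)(u,u)$, where $Q=(\bar Q,Q_n)$ has bounded derivatives. Hence
\begin{equation}\label{eq:W}
W=w+(\eps\bar Q,Q_n)(\Delta_\eps z,\Delta_\eps w)(w^\eps,w^\eps),\qquad w^\eps:=(\bar w,\eps w_n).
\end{equation}
A formula of the same type expresses $w$ in terms of $W$.

Write $w=\varrho\theta$ with $|\theta|=1$. By \eqref{eq:W}, $W/\varrho$ is a smooth function of $(z,\varrho,\theta)$ up to $\varrho=0$, and its derivatives grow at most polynomially in $\varrho$, uniformly in $z$ and $\eps$. The same is true of $\partial W/\partial w$ and $\partial w/\partial W$. Recall that $V=W/|\bar W|$ and $\dot z(t)=(\partial w/\partial W)V$. On the support of the integrand, \eqref{eq:geod} and the formula for $w$ give
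\[
t/2\leq\varrho\leq Ct(1+t+|\lambda|),\qquad
e^{-\lambda^2/2\alpha+w_n}\leq e^{-\lambda^2/2\alpha+\lambda t-3\alpha t^2/4}\leq e^{-c(t^2+\lambda^2)}.
\]
It follows that
\[
\Pi_\eps G(z)=\int\varrho^{1-n}k_\eps(z,\varrho,\theta)\,G(z+w)\,dw,
\]
where the derivatives of $k_\eps$ are bounded by a polynomial in $(t,|\lambda|)$ times $e^{-c(t^2+\lambda^2)}$. In particular, $k_\eps$ is smooth on $\R^n\times[0,\infty)\times\Ss^{n-1}$, including where $\bar W=0$, and it decays rapidly in $\varrho$.

As $(\eta,\eps)\to0$, the right-hand side of \eqref{eq:W} tends to $(\bar w,w_n+\alpha(\bar w))$. So $k_\eps$ tends to the corresponding function $k_0$ for $\Pi_0$, with its derivatives, on sets where $t+|\lambda|$ is bounded. By the Gaussian bound, the convergence holds in the seminorms $\sup(1+\varrho)^j|\partial^\beta k|$, up to any order allowed by $m$. An operator with a kernel of this form is pseudodifferential of order $-1$, and its norm $H^2\to H^3$ is controlled by finitely many of these seminorms. This proves the second statement.

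Finally, $e^{z_n(t)}(D_\eps P)(\dot z,\dot z)=\frac d{dt}\big(e^{z_n(t)}P(\dot z)\big)$. After an integration by parts in $t$, the operator $\Pi_\eps D_\eps$ has a kernel of the same form, which contains the factor $\eps\vartheta'(\eps t)$. This kernel is supported in $t\geq T/\eps$. It is therefore smooth, and its derivatives are $O(\eps^j(1+\varrho)^{-j})$ for every $j$. The third statement follows.
\end{proof}

\begin{lemma}\label{lem:ell}
There is $c>0$ such that, for all $\xi\in\R^n$, all $P$, and all $G$ orthogonal to the range of $D_0(\xi)$,
\[
|D_0(\xi)P|\geq c\langle\xi\rangle|P|,\qquad
\langle\Pi_0(\xi)G,G\rangle\geq c\langle\xi\rangle^{-1}|G|^2 .
\]
\end{lemma}

\begin{proof}
Put $\sigma=1+i\xi_n$ and $\kappa=\bar\xi\cdot\omega$. For $V=(\omega,\lambda)$ we have
\begin{equation}\label{eq:D0}
(D_0(\xi)P)(V,V)=(i\kappa+\sigma\lambda)P(V)-2\alpha(\omega)P_n .
\end{equation}
If this vanishes identically, then taking $\omega=0$ gives $P_n=0$, and then $P=0$. The principal symbol $P\mapsto i\xi\odot P$ is injective as well. The first inequality follows by compactness.

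In the integral defining $\Pi_0(\xi)$, replace $t$ by the variable $\lambda_1=\lambda-2\alpha t$. Then $\dot z=(\omega,\lambda_1)$ and $w_n=(\lambda^2-\lambda_1^2)/4\alpha$, so that
\[
e^{-\lambda^2/2\alpha+w_n+i\xi\cdot w}=\overline{e(\lambda)}\,e(\lambda_1),\qquad
e(\lambda):=\exp\Big(-\frac{i\kappa\lambda}{2\alpha}-\frac{\sigma\lambda^2}{4\alpha}\Big).
\]
Computing the Gaussian integrals, we get
\begin{align*}
\langle\Pi_0(\xi)G,G\rangle
&=\int\frac{\chi(\omega)}{2\alpha}\Big|\int e(\lambda)G(V,V)\,d\lambda\Big|^2d\omega\\
&=\frac{2\pi}{|\sigma|}\int\chi(\omega)\exp\Big(-\frac{\kappa^2}{2\alpha|\sigma|^2}\Big)|q_G(\omega)|^2\,d\omega,
\end{align*}
where
\[
q_G(\omega)=G(V_*,V_*)+\frac{2\alpha(\omega)}\sigma G_{nn},\qquad V_*=(\omega,-i\kappa/\sigma).
\]
The function $q_G$ is a quadratic form in $\omega$. By \eqref{eq:D0}, it vanishes when $G$ is in the range of $D_0(\xi)$. Since $\sigma\neq0$, \eqref{eq:D0} also shows that every $G$ is congruent modulo this range to a tangential tensor $G_1$, and then $q_G(\omega)=G_1(\omega,\omega)$. So the Hermitian form $\langle\Pi_0(\xi)G,G\rangle$ vanishes exactly on the range of $D_0(\xi)$. This gives the second inequality for bounded $\xi$.

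For large $\xi$ we use the principal symbol of $\Pi_0$, which is the Fourier transform of $\varrho^{1-n}k_0(0,\theta)$. Its Hermitian form is
\[
2\pi\iint\delta(\xi\cdot V)\,\chi(\omega)e^{-\lambda^2/2\alpha}|G(V,V)|^2\,d\lambda\,d\omega .
\]
The open cone generated by the vectors $V$ with $\chi(\omega)>0$ meets $\xi^\perp$. If $\xi_n\neq0$ this is seen by choosing $\lambda$, and if $\xi_n=0$ it follows from the choice of $\chi$. Hence the form vanishes only if $G$ vanishes on $\xi^\perp$, that is, if $G=\xi\odot P$ for some $P$. As $|\xi|\to\infty$ with $\xi/|\xi|\to\hat\xi$, the range of $D_0(\xi)$ converges to $\{\hat\xi\odot P\}$. We conclude by compactness.
\end{proof}

\subsection{Functional estimates}

The next estimate loses derivatives and powers of $\tau$. These losses will be harmless.

\begin{proposition}\label{prop:carleman}
There are $\eta,\tau_0,C>0$ such that, for all admissible $\Gamma$, all $\tau\geq\tau_0$ and all smooth compactly supported tangential $f$,
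\[
\|e^{-\tau r}f\|_{L^2}\leq C\tau^C\sum_{|\beta|\leq3}\ \sup_{v=(\omega,\mu)\in\Omega\times[-1,1]}
\big\|e^{-\tau(r+\mu^2/2\alpha)}\partial_x^\beta If(\cdot,v)\big\|_{L^2}.
\]
\end{proposition}

\begin{proof}
Put $\eps=\tau^{-1/2}$, and let $U$ be the tangential tensor with components $U_{ab}(z)=e^{-z_n}f_{ab}(\Delta_\eps z)$. By Lemmas \ref{lem:op} and \ref{lem:ell}, the operator $D_0^*D_\eps:H^3\to H^1$ is invertible when $\eta$ and $\eps$ are small. Set
\[
P=(D_0^*D_\eps)^{-1}D_0^*U,\qquad G=U-D_\eps P,
\]
so that $D_0^*G=0$. Lemma \ref{lem:ell} gives $\|G\|_{H^2}\leq C\|\Pi_0G\|_{H^3}$. By Lemma \ref{lem:op},
\begin{equation}\label{eq:G}
\|G\|_{H^2}\leq C\|\Pi_\eps G\|_{H^3}\leq C\|\Pi_\eps U\|_{H^3}+o(1)\|P\|_{L^2}.
\end{equation}
Since $U$ is tangential and $\Gamma$ is admissible, the $nn$ and $an$ components of $U=G+D_\eps P$ read
\[
(1+\partial_n)P_n=-G_{nn},\qquad
(1+\partial_n)P_a+\partial_aP_n-2(\Gamma_\eps)^b_{an}P_b=-2G_{an}.
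\]
The operator $(1+\partial_n)^{-1}$ is bounded on every Sobolev space, and $(\Gamma_\eps)^b_{an}$ is small in $\mathcal C^1$. We get first $\|P_n\|_{H^2}\leq C\|G\|_{H^2}$, and then $\|P\|_{H^1}\leq C\|G\|_{H^2}$. The last term of \eqref{eq:G} can thus be absorbed, and
\[
\|U\|_{L^2}\leq C\|G\|_{H^2}\leq C\|\Pi_\eps U\|_{H^3}.
\]
The $t$-integral in $\Pi_\eps U(z)$ equals $\eps^{-1}e^{-\tau r}If(x,(\omega,\mu))$, with $x=\Delta_\eps z$ and $\mu=\eps\lambda$. Moreover $\lambda^2=\tau\mu^2$. Returning to the variable $x$ and integrating over $|\lambda|\leq\eps^{-1}$ costs only powers of $\tau$.
\end{proof}

\subsection{The local nonlinear problem}\label{ss:local}

\begin{proposition}\label{prop:local}
Let $g$ and $g'$ be metrics near $0\in\R^n$, each of the form $dr^2+g_{ab}(y,r)dy^ady^b$, which agree on $\{r<c_0|y|^2\}$ for some $c_0>0$. Suppose that $\alpha(\omega)=-\frac12\Hess_gr|_0(\omega,\omega)$ and $\Omega$ satisfy \eqref{eq:omega}.

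Suppose also that the following holds for every $g$-geodesic $\gamma:[s_0,s_1]\to\R^n$ which stays close enough to $0$, has directions close enough to $\Omega\times\{0\}$, and has both endpoints in $\{r<0\}$: the $g'$-geodesic with velocity $\dot\gamma(s_0)$ at time $s_0$ is at $\gamma(s_1)$ at time $s_1$.

Then $g=g'$ near $0$.
\end{proposition}

\begin{proof}
\textit{Step 1: rescaling.} Pull back both metrics by $\Delta_\delta$. The set $\{r<c_0|y|^2\}$ is unchanged. As $\delta\to0$, both Levi-Civita connections converge to $\Gamma^0$, smoothly on compact sets. Fix a ball $B$ so large that the geodesics of \eqref{eq:geod} which meet $\{c_0|y|^2\leq r\leq2\}$ stay well inside $B$. For $\delta$ small, the connection of $g$ agrees on $B$ with an admissible connection $\Gamma$, obtained by cutting off its difference with $\Gamma^0$. Also, for $\delta$ small, the hypothesis applies to all subsegments of these geodesics with endpoints in $\{r<0\}$. We fix such a $\delta$. From now on, constants may depend on $g$ and $g'$.

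Let $f$ be $g'-g$ multiplied by a function of $r$ which equals $1$ for $r\leq1$ and $0$ for $r\geq2$, and extended by zero. It is smooth, tangential and supported in $\{c_0|y|^2\leq r\leq2\}$. Put
\[
A(\rho):=\|f\|_{L^2(\{r\leq\rho\})}.
\]
Let $u$ be a function whose derivatives of all orders are bounded, and let $\theta<1$. On a half-space, the Gagliardo--Nirenberg inequalities bound any derivative of $u$ in sup norm by $C\|u\|^\theta$. Here $\|u\|$ may be the $L^2$ norm or the sup norm on that half-space, and $C$ does not depend on the half-space.

\smallskip
\textit{Step 2: the quadratic estimate.} Let $v=(\omega,\mu)\in\Omega\times[-1,1]$, and suppose that $r(x)+\mu^2/2\alpha\leq\rho\leq\frac12$. By \eqref{eq:geod}, the geodesic $\gamma$ issued from $(x,v)$ lies in $\{r\leq\rho\}$, and it lies in $\{r<0\}$ for $T\leq|s|\leq2T$. Suppose that it meets the support of $f$, since otherwise $If(x,v)=0$.

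Let $\gamma_1:[-T,T]\to B$ be the $g'$-geodesic with the same velocity as $\gamma$ at time $-T$. By hypothesis, $\gamma_1(T)=\gamma(T)$. The curve $\gamma$ solves the geodesic equation of $g'$ up to an error controlled by the $1$-jet of $f$ along $\gamma$. So Gronwall's lemma gives
\[
\|\gamma-\gamma_1\|_{\mathcal C^1}\leq C\|f\|_{\mathcal C^1(\{r\leq\rho\})}.
\]
Let $\mathcal E$ and $\mathcal E'$ be the energies $\int_{-T}^T|\dot c|^2ds$ of a curve $c$ for $g$ and $g'$. The two geodesics have the same speed, so $\mathcal E(\gamma)=\mathcal E'(\gamma_1)$. Since $\gamma_1$ is a critical point of $\mathcal E'$ with fixed endpoints,
\[
|If(x,v)|=|\mathcal E'(\gamma)-\mathcal E'(\gamma_1)|\leq C\|\gamma-\gamma_1\|^2_{\mathcal C^1}\leq CA(\rho)^{2\theta}.
\]
For fixed $v$, this holds for all $x$ in a half-space. We interpolate once more in $x$ and take $\theta$ close to $1$. With $p=3/2$, we obtain
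\begin{equation}\label{eq:quad}
|\partial_x^\beta If(x,v)|\leq CA(\rho)^p\qquad\text{if }|\beta|\leq3\text{ and }\rho:=r(x)+\mu^2/2\alpha\leq\tfrac12 .
\end{equation}

\textit{Step 3: iteration.} Put $a(\tau)=\sup_{0\leq\rho\leq1/2}e^{-\tau\rho}A(\rho)$, so that $a(\tau)\leq\|e^{-\tau r}f\|_{L^2}$. The functions $If(\cdot,v)$ are supported in a fixed compact set and have bounded derivatives. We apply Proposition \ref{prop:carleman}, using \eqref{eq:quad} where $\rho\leq\frac12$ and the trivial bound elsewhere. This gives
\[
a(p\tau)\leq C\tau^C\big(a(\tau)^p+e^{-p\tau/2}\big)\qquad(\tau\geq\tau_0).
\]
Choose $L$ with $L(p-1)>C$, and put $b(\tau)=\tau^L\big(a(\tau)+e^{-\tau/2}\big)$. Then $b(p\tau)\leq b(\tau)^p$ for all large $\tau$.

Since $f$ vanishes to infinite order on $\{r=0\}$, we have $A(\rho)=O(\rho^\infty)$, and hence $a(\tau)=O(\tau^{-\infty})$. So $b(\tau_1)<1$ for some large $\tau_1$. Along the sequence $\tau_j=p^{j-1}\tau_1$ we get $a(\tau_j)\leq b(\tau_j)\leq e^{-c\tau_j}$ for some $c>0$. Therefore $A(\rho)=0$ for $\rho<\min(c,\frac12)$.
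\end{proof}

\subsection{Choosing a direction at random}

For $s>0$, $|c|<1$ and $0<|y|<1$, define
\[
R(c,y):=\frac{(1-yc)^{-s}-1-syc}{(1-y^2)^{-s/2}-1},\qquad
w(c):=(s+2)\,c^2(1-c^2)^{-s/2}.
\]

\begin{lemma}\label{lem:random}
Suppose that one of the following holds:
\begin{enumerate}
\item[(i)] $k\geq3$, and $s$ is larger than $\frac25(k-3)$ and sufficiently close to it;
\item[(ii)] $0<\epsilon<\frac14$, $s=(1-2\epsilon)k$ and $k\geq k_0(\epsilon)$.
\end{enumerate}
Then, for every probability measure $\nu$ on the open unit ball of $\R^k$, there is a unit vector $v$ such that
\[
\int w(\langle v,\theta\rangle)\,d\nu(\theta)<\infty
\qquad\text{and}\qquad
\sup_{0<|y|<1}\int R(\langle v,\theta\rangle,y)\,d\nu(\theta)<1 .
\]
\end{lemma}

\begin{proof}
By Taylor's formula,
\begin{equation}\label{eq:taylor}
R(c,y)=\frac{\int_0^y(y-u)\,(s+1)c^2(1-uc)^{-s-2}\,du}{\int_0^y(y-u)\,(1+(s+1)u^2)(1-u^2)^{-s/2-2}\,du}.
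\end{equation}
We have $(1-uc)^2\geq(1-u^2)(1-c^2)$ and $1-uc\geq1-|u|$. By Cauchy--Schwarz, $(1+|u|)^2\leq\frac{s+2}{s+1}(1+(s+1)u^2)$. Comparing the integrands in \eqref{eq:taylor}, we deduce
\begin{equation}\label{eq:Rw}
0\leq R(c,y)\leq w(c).
\end{equation}

(i) Let $v$ be uniformly distributed on $\Ss^{k-1}$. The function $w$ increases with $|c|$, so $\E\,w(\langle v,\theta\rangle)\leq\E\,w(v_1)$. The variable $v_1^2$ follows the Beta distribution with parameters $\frac12$ and $b=\frac{k-1}2$. Put $b'=b-\frac s2$. Log-convexity of the Gamma function gives
\[
\frac{\Gamma(b+\frac12)}{\Gamma(b)}\leq\sqrt b,\qquad
\frac{\Gamma(b')}{\Gamma(b'+\frac12)}\leq\frac{\sqrt{b'+\frac12}}{b'}.
\]
Hence
\[
\E\,w(v_1)=(s+2)\frac{B(\frac32,b')}{B(\frac12,b)}\leq\frac{(s+2)\sqrt{k-1}}{(k-1-s)\sqrt{k-s}} .
\]
At $s=\frac25(k-3)$, the square of the right-hand side equals
\[
\frac{20(k^2+k-2)}{27k^2+18k+3}<1 .
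\]
So for $s$ slightly larger, some $v$ satisfies $\int w(\langle v,\theta\rangle)\,d\nu<1$. We conclude by \eqref{eq:Rw}.

\smallskip
(ii) We use the fact that most one-dimensional projections of a measure in high dimension are close to mixtures of Gaussians, as in \cite{DF}. All limits below are taken as $k\to\infty$ and are uniform in $\nu$.

The matrix $H=\int\theta\otimes\theta\,d\nu$ has trace at most $1$. Its eigenvectors with eigenvalue at most $1/\epsilon k$ therefore span a space of dimension $k'\geq(1-\epsilon)k$. We replace $\nu$ by its projection on this space, so that $\|H\|\leq1/\epsilon k$ and $s/k'\leq1-\epsilon$. Let $v$ be uniformly distributed on the unit sphere of this space, and put $z=\sqrt s\,\langle v,\theta\rangle$.

A coordinate of $v$ has density at most $C\sqrt k\,(1-c^2)^{(k'-3)/2}$, and $k'-3-s\geq\epsilon s/2$ for large $k$. Hence, for $A>0$,
\[
\E\int_{|z|>A}w(\langle v,\theta\rangle)\,d\nu\leq C\int_{|z|>A}z^2e^{-\epsilon z^2/4}\,dz .
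\]
By Markov's inequality, we can fix $A=A(\epsilon)$ such that, with probability at least $\frac12$,
\begin{equation}\label{eq:tail}
\int_{|z|>A}w(\langle v,\theta\rangle)\,d\nu\leq\epsilon/4 .
\end{equation}

Next, uniformly in $|z|\leq A$ and $0<|u|<\sqrt s$,
\begin{equation}\label{eq:limit}
R\Big(\frac z{\sqrt s},\frac u{\sqrt s}\Big)-R_\infty(z,u)\longrightarrow0,\qquad
R_\infty(z,u):=\frac{e^{uz}-1-uz}{e^{u^2/2}-1}.
\end{equation}
For bounded $u$ this follows from \eqref{eq:taylor}. For $|u|\geq1$, both terms are $O(e^{2A|u|-u^2/2})$.

Let $\zeta$ be a smooth compactly supported function with values in $[0,1]$, equal to $1$ on $[-A,A]$. The functions $\zeta R_\infty(\cdot,u)$, $u\neq0$, form a precompact family for the sup norm. Choose a finite $\epsilon/4$-net in this family, and let $\varphi=\zeta R_\infty(\cdot,u)$ belong to the net. If $Z$ is a standard Gaussian variable and $\sigma^2\leq1-\epsilon$, then
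\[
\E\,\varphi(\sigma Z)\leq\E\,R_\infty(\sigma Z,u)=\frac{e^{\sigma^2u^2/2}-1}{e^{u^2/2}-1}\leq1-\epsilon .
\]
Since $\sqrt{k'}\,v_1$ converges in law to $Z$, the function $X(v)=\int\varphi(z)\,d\nu$ has mean at most $1-\epsilon+o(1)$. Its gradient satisfies
\[
|\nabla X|^2\leq s\,\Big|\int\varphi'(z)\,\theta\,d\nu\Big|^2\leq s\,\|H\|\,\|\varphi'\|_\infty^2\leq\|\varphi'\|_\infty^2/\epsilon .
\]
By the Poincar\'e inequality on the sphere, the variance of $X$ is $O(1/k')$. So for large $k$ there is a vector $v$ which satisfies \eqref{eq:tail}, and for which $X(v)\leq1-\epsilon+o(1)$ for every $\varphi$ in the net. For this $v$, \eqref{eq:Rw}, \eqref{eq:tail} and \eqref{eq:limit} give
\[
\sup_y\int R(\langle v,\theta\rangle,y)\,d\nu\leq1-\epsilon/2+o(1)<1 .
\]
The integral of $w$ is finite by \eqref{eq:tail}.
\end{proof}

\section{End of the proof}

In \S\S\ref{ss:cross}--\ref{ss:sweep}, $(M,g)$ and $(M',g')$ have dimension $n\geq3$, strictly convex boundaries and the same scattering data. We shall often use that two local isometries on a connected open set coincide as soon as they coincide on a nonempty open subset.

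\subsection{Crossing a hypersurface}\label{ss:cross}

\begin{lemma}\label{lem:cross}
Let $W\subset M$ be an open neighborhood of $\partial M$, and let $\iota:W\to M'$ be a local isometry equal to $\iota_0$ near $\partial M$. Let $x_0$ be an interior point. Let $\varphi$ be a smooth function on $M$ with $d\varphi(x_0)\neq0$, which has the escape property at $x_0$ and satisfies $\{\varphi>\varphi(x_0)\}\subset W$.

Then there is an isometry from a neighborhood of $x_0$ onto an open subset of $M'$ which agrees with $\iota$ on $\{\varphi>\varphi(x_0)\}$ near $x_0$.
\end{lemma}

\begin{proof}
We may assume that $\varphi(x_0)=0$. The unit vectors $v\in\ker d\varphi(x_0)$ satisfying the conditions of Definition \ref{def:escape} form a symmetric open subset of the unit sphere of $\ker d\varphi(x_0)$, and this subset meets every hyperplane. It therefore contains a compact symmetric set $\Omega$ whose interior meets every hyperplane.

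\smallskip
\textit{Step 1: lengths.} Let $v\in\Omega$. Choose $x_j\to x_0$ with $\varphi(x_j)>0$, and unit vectors $v_j\in\ker d\varphi(x_j)$ with $v_j\to v$. For large $j$, the geodesic $\gamma_{v_j}$ lies entirely in $\{\varphi>0\}$. This follows from the convexity of $\varphi\circ\gamma_{v_j}$ for small times, and from continuity for the other times. Its image under $\iota$ is the $g'$-geodesic with the same incoming vector, so these two geodesics have the same length. By \eqref{eq:length}, $\ell'=\ell$ near the incoming vector of $\gamma_v$.

Let $\gamma$ be a maximal geodesic close to $\gamma_v$, and let $\gamma'$ be the $g'$-geodesic with the same incoming vector, parametrized by the same interval. They also have the same outgoing vector. Hence
\begin{equation}\label{eq:ends}
\gamma'=\iota\circ\gamma\ \text{ on every initial or final interval on which $\gamma$ stays in }W .
\end{equation}
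In particular, $\iota(\gamma_v(t))$ tends to an interior point $x_0'$ of $M'$ as $t\to0$. Since $\iota$ is Lipschitz on $\{\varphi>0\}$ near $x_0$, the point $x'_0$ is the limit of $\iota$ at $x_0$ within this set.

\smallskip
\textit{Step 2: normal coordinates.} Let $\Sigma$ be the zero set of $\varphi-\epsilon\,d(x_0,\cdot)^2$ near $x_0$, with $\epsilon>0$ small. Let $(y,r)$ be normal coordinates for $\Sigma$, centered at $x_0$ and orthonormal there, with $r$ increasing in the direction of $-\nabla\varphi$. For $\epsilon$ small, $\Hess r$ is negative on $\Omega$. For some $c_0>0$, the set $\{r<c_0|y|^2\}$ is contained in $\{\varphi>0\}$ near $x_0$.

Fix a small $r_0>0$. Let $\Psi(y,r)$ be the point reached at time $r+r_0$ by the $g'$-geodesic with initial velocity $d\iota(\partial_r)$ at $\iota(y,-r_0)$. Since $x_0'$ is an interior point, $\Psi$ is defined and smooth near $x_0$. It equals $\iota$ on $\{r<c_0|y|^2\}$, so $d\Psi(x_0)$ is a linear isometry by continuity. Thus $g''=\Psi^*g'$ is a metric near $x_0$ which agrees with $g$ on $\{r<c_0|y|^2\}$. By the Gauss lemma, it has the form $dr^2+g''_{ab}dy^ady^b$.

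\smallskip
\textit{Step 3: conclusion.} Let $\gamma:[s_0,s_1]\to M$ be a geodesic segment close to $x_0$, with directions close to $\Omega$ and endpoints in $\{r<0\}$. If it stays in $\{r<0\}$, it is also a $g''$-geodesic. Otherwise, consider its maximal extension, which is close to $\gamma_v$ for some $v\in\Omega$. The function $r\circ\gamma$ is concave on a time interval of fixed size, so on this interval $\gamma$ stays in $\{r<0\}$ before $s_0$ and after $s_1$. Outside this interval, $\gamma$ stays in $\{\varphi>0\}$ by continuity. By \eqref{eq:ends}, $\gamma'$ agrees with $\Psi\circ\gamma$ near the times $s_0$ and $s_1$. Between these times $\gamma'$ is short, so it stays in the image of $\Psi$.

The hypotheses of Proposition \ref{prop:local} thus hold for $g$ and $g''$, and $\Psi$ is an isometry near $x_0$. It agrees with $\iota$ on $\{\varphi>0\}$ near $x_0$, because this set is locally a half-ball.
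\end{proof}

\subsection{Proof of Theorem \ref{th1}}\label{ss:sweep}

Let $F$ have the escape property at every interior point. Let $U$ be an open collar of $\partial M$, so thin that $\iota_0$ is an isometry on it and that $Q=M\setminus U$ has smooth strictly convex boundary.

\smallskip
\textit{Step 1: stability of the escape property.} There are $\kappa>0$ and a $\mathcal C^2$ neighborhood $\mathcal N$ of $F$ such that every $\varphi\in\mathcal N$ has the escape property at every point of $Q$, with a vector satisfying $\Hess\varphi(v,v)\geq\kappa$.

Indeed, let $\varphi_j\to F$ in $\mathcal C^2$ and $x_j\to x\in Q$, and let $P_j\subset\ker d\varphi_j(x_j)$ be subspaces of dimension $n-2$ converging to $P$. Take $v\in P$ as in Definition \ref{def:escape}, and unit vectors $v_j\in P_j$ tending to $v$. The geodesics $\gamma_{v_j}$ converge to $\gamma_v$, since $\gamma_v$ meets $\partial M$ transversally. The functions $\varphi_j\circ\gamma_{v_j}$ are critical at $0$ and uniformly convex near $0$. Away from $0$, they exceed $\varphi_j(x_j)$ for large $j$, by uniform convergence. The claim follows by compactness.

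We shrink $\mathcal N$ so that the Hessians of any two of its elements differ by less than $\kappa$.

\smallskip
\textit{Step 2: avoiding critical points.} Choose a smooth Morse function $F_0$ in the interior of $\mathcal N$. At each critical point $p\in Q$, the Hessian of $F_0$ has a positive eigenvalue. Take coordinates $u$ centered at $p$ in which this Hessian is diagonal, with first entry $\lambda_1>0$. Near each such $p$, set
\[
F_1=F_0+\zeta(u)(\sigma+\delta u_1),\qquad0<\sigma\ll\delta^2\ll1,
\]
where $\zeta$ is a cutoff function equal to $1$ near $p$. Elsewhere, set $F_1=F_0$. Then $F_1\in\mathcal N$ and $F_1(p)>F_0(p)$. The only critical point $q$ of $F_1$ in the support of $\zeta$ satisfies $u_1(q)=-\delta/\lambda_1+O(\delta^2)$, so $F_1(q)<F_0(q)$.

Put $G=\max(F_0,F_1)$, and call $F_i$ \textit{active} at $x$ if $F_i(x)=G(x)$. By construction, a function which is active at a point of $Q$ is not critical there.

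\smallskip
\textit{Step 3: layer stripping.} Put $W_c=U\cup\{G>c\}$. Say that $c$ is \textit{good} if $\iota_0|_U$ extends to a local isometry $\iota:W_c\to M'$. By the escape property, every point of $W_c$ is joined to $U$ within $W_c$, so this extension is unique. Consequently, a decreasing limit of good values is good. Every $c\geq\max G$ is good.

Let $c$ be good, and let $x\in Q$ with $G(x)=c$. Let $\varphi$ be active at $x$. Lemma \ref{lem:cross} gives an isometry $\Psi_x$ near $x$ which agrees with $\iota$ on $\{\varphi>c\}$.

We claim that $\Psi_x$ agrees with $\iota$ on all of $W_c$ near $x$. Near $x$, the set $W_c$ is the union of at most three half-balls. These are $\{\varphi>c\}$, the set $\{\wt\varphi>c\}$ if the other function $\wt\varphi$ is also active, and $U$ if $x\in\partial Q$. It suffices to show that the last two meet the first arbitrarily close to $x$.
\begin{itemize}
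\item By Step 1, there is a unit vector $v\in\ker d\varphi\cap\ker d\wt\varphi$ with $\Hess\varphi(v,v)\geq\kappa$. Then $\Hess\wt\varphi(v,v)>0$, so $\gamma_v(t)$ lies in both $\{\varphi>c\}$ and $\{\wt\varphi>c\}$ for small $t\neq0$.
\item Likewise, there is $v\in\ker d\varphi\cap T_x\partial Q$ with $\Hess\varphi(v,v)>0$. Since $\partial Q$ is strictly convex, $\gamma_v(t)$ lies in both $\{\varphi>c\}$ and $U$ for small $t\neq0$.
\end{itemize}
This proves the claim.

Choose $\rho_x>0$ such that $\Psi_x$ is defined on $B(x,3\rho_x)$ and agrees with $\iota$ on $W_c\cap B(x,3\rho_x)$. Suppose that $B(x,\rho_x)$ meets $B(x_1,\rho_{x_1})$, with $\rho_{x_1}\leq\rho_x$. The second ball is then contained in $B(x,3\rho_x)$, and it meets $W_c$. So $\Psi_x=\Psi_{x_1}$ on it. Thus $\iota$ extends to the union of $W_c$ and the balls $B(x,\rho_x)$. By compactness of $Q$, this union contains $W_{c'}$ for some $c'<c$.

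It follows that every $c$ is good, and we obtain a local isometry $\iota:M\to M'$. It maps the interior to the interior and $\partial M$ bijectively to $\partial M'$. As $M$ is compact and $M'$ is connected, $\iota$ is a covering. It has a single sheet over $\partial M'$, so it is an isometry. \qed

\subsection{Proof of Theorems \ref{th2} and \ref{th0}}

Put $k=n-2$. Under assumption (i) or (ii) of Theorem \ref{th0}, we can choose $s>h$ satisfying the corresponding assumption of Lemma \ref{lem:random}. In case (ii), we apply the lemma with a smaller value of $\epsilon$.

For $p\in\mathcal O$, put $u_p=\cosh d(\cdot,p)$. We have $|du_p|\leq u_p$, and the Hessian comparison theorem gives
\[
u_p\,g\leq\Hess u_p\leq Cu_p\,g,
\]
where $C$ depends on a lower bound for the curvature. Since $s>h$, the series $\Phi=\sum_pu_p^{-s}$ converges locally in $\mathcal C^2$. It is invariant under $\pi_1(M)$, so it defines a positive function on $M$, and $F=-\Phi$.

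Fix an interior point $x$, which we lift to $\wt M$, and a $k$-dimensional subspace $P\subset\ker d\Phi(x)$. Let $\theta_p\in P$ be the orthogonal projection of $-\nabla\log u_p(x)$. It satisfies $|\theta_p|<1$. Define the probability measure
\[
\nu=\frac1{\Phi(x)}\sum_{p\in\mathcal O}u_p(x)^{-s}\,\delta_{\theta_p}.
\]
It has mean zero, because $d\Phi(x)$ vanishes on $P$. Let $v\in P$ be the unit vector given by Lemma \ref{lem:random}, and write $c=\langle v,\theta\rangle$.

Along $\gamma_v$ we have $\ddot u_p\geq u_p$. Therefore
\[
u_p(\gamma_v(t))\geq u_p(x)\big(\cosh t-\langle v,\theta_p\rangle\sinh t\big),
\]
and hence
\begin{equation}\label{eq:Phi}
\frac{\Phi(\gamma_v(t))}{\Phi(x)}\leq\int(\cosh t-c\sinh t)^{-s}\,d\nu .
\end{equation}
Put $y=\tanh t$. The right-hand side of \eqref{eq:Phi} equals $(1-y^2)^{s/2}\int(1-yc)^{-s}d\nu$. We know that $\int c\,d\nu=0$, and that $\int R(c,y)\,d\nu\leq1-\kappa$ for some $\kappa>0$ and all $y$. By the definition of $R$,
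\[
\frac{\Phi(\gamma_v(t))}{\Phi(x)}\leq1-\kappa\big(1-(\cosh t)^{-s}\big).
\]
This shows that $F(\gamma_v(t))>F(x)$ for $t\neq0$, and that $\Hess F(v,v)\geq\kappa s\,\Phi(x)>0$.

It remains to see that $\gamma_v$ has finite length. The integrand in \eqref{eq:Phi} tends to $0$ as $|t|\to\infty$. It is bounded by $(1-c^2)^{-s/2}$, which is $\nu$-integrable because $w(c)$ is. So the right-hand side of \eqref{eq:Phi} tends to $0$. But $\Phi$ is bounded below by a positive constant on the compact manifold $M$. Hence $\gamma_v$ reaches the boundary in both directions.

This proves Theorem \ref{th2}. Together with Theorem \ref{th1}, it gives Theorem \ref{th0}. \qed

\begin{proof}[Proof of Corollary \ref{coro}]
The marked boundary distance near the diagonal determines the induced metric on $\partial M$. For either metric, each geodesic joining two boundary points is the only one in its homotopy class. By the first variation formula, the tangential parts of its initial and final velocities are given by the differential of the marked boundary distance. So $g$ and $g'$ have the same scattering data, and geodesics of $g$ and $g'$ with the same incoming vector are homotopic with fixed endpoints.

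Theorem \ref{th0} gives an isometry $\phi$ fixing the boundary. It sends each $g$-geodesic loop based at $x\in\partial M$ to the $g'$-geodesic with the same incoming vector. So it acts trivially on $\pi_1(M,x)$. Since $M$ is aspherical, $\phi$ is homotopic to the identity.
\end{proof}

\end{document}
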